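\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=red]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb{R}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\pv}{\operatorname{p.v.}}
\newcommand{\sgn}{\operatorname{sgn}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Roll-up of vortex sheets in finite time]{Vortex sheets with rough strength and roll-up in finite time}
\author{Claude}
\date{Autonomous unpublished manuscript}
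\keywords{Birkhoff--Rott equation, Kelvin--Helmholtz instability, logarithmic spiral, BMO, Carleson measure}

\begin{abstract}
The Birkhoff--Rott equation for a planar vortex sheet is treated as an elliptic boundary value problem in the half-plane of circulation and time. For every measurable vortex strength which is uniformly close to a constant, we construct a global solution that has this strength at time zero and is analytic afterwards. The proof is a fixed point argument in spaces defined by Carleson measures, and it controls the tangent angle only in $BMO$. A jump of the strength makes the initial curve spiral, at a rate which we compute. Reversing time, we obtain arbitrarily small periodic analytic perturbations of the flat sheet which roll up in finite time into spirals with infinitely many turns. The spirals can be placed on any prescribed countable set.
\end{abstract}

\maketitle
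\tableofcontents

\section{Introduction and statements of main results}\label{S1}

This paper is concerned with the singularities which an analytic vortex sheet can develop in finite time. A vortex sheet is a curve in the plane across which the tangential velocity of an ideal, otherwise irrotational, fluid jumps. Parametrize it by $z(\alpha,t)\in\mathbb C$, where $2\alpha$ is the circulation. The size of the jump, called the strength of the sheet, is then $2/|z_\alpha|$, and the Euler equations reduce to the Birkhoff--Rott equation
\begin{equation}\label{BR}
\partial_t\bar z(\alpha,t)=\frac1{\pi i}\pv\int_\R\frac{d\beta}{z(\alpha,t)-z(\beta,t)};
\end{equation}
see \cite[Chapter 9]{MB}. The flat sheet $z=\alpha$ is stationary. For periodic sheets the integral converges at infinity as a principal value. For general unbounded sheets we use the $\alpha$-derivative of \eqref{BR},
\begin{equation}\label{dBR}
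\partial_t\bar z_\alpha(\alpha,t)=\frac i\pi\pv\int_\R\frac{z_\alpha(\alpha,t)-z_\alpha(\beta,t)}{(z(\alpha,t)-z(\beta,t))^2}\,d\beta,
\end{equation}
which does not see time-dependent translations of the plane.

The Cauchy problem for \eqref{BR} is locally solvable for analytic data \cite{SSBF}. Moore's asymptotic analysis \cite{Mo} predicts that the curvature blows up in finite time, and computations with a regularized kernel show the sheet rolling up into spirals \cite{Kr}. Singular solutions were constructed rigorously by Duchon and Robert \cite{DR} and by Caflisch and Orellana \cite{CO}. These authors prescribe half of the data at $t=0$, obtain a solution which is analytic for $t>0$, and reverse time. In \cite{DR} the prescribed derivative is small in the Wiener algebra, and in \cite{CO} it is H\"older continuous. Wu \cite{Wu} solved the corresponding local problem for large data with $\log z_\alpha\in H^{3/2}$. In all these results the sheet is still a $C^1$ curve at the singular time. In the other direction, Lebeau \cite{Le} and Wu \cite{Wu} proved that a sheet with little regularity is analytic at interior times of its existence interval. Wu's theorem reaches the scale invariant class of chord-arc sheets whose strength is bounded above and below and for which $\log z_\alpha$ is locally small in $BMO$. Exact spiral solutions, going back to Prandtl, are also known \cite{EG,CKO}, but they are singular at all times. We refer to \cite{BL} for a survey.

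Two questions remain after these works. Is there an existence theory at the level of Wu's regularity theorem, for strengths which are merely bounded and measurable? Can an analytic sheet lose its tangent, and in particular roll up, in finite time? To the best of our knowledge both have been open. We answer the first for strengths close to a constant, and we use this to answer the second affirmatively.

Write $z_\alpha=e^w$ and $w=a+ib$, so that $2e^{-a}$ is the strength and $b$ is the tangent angle. With $\Lambda=|\partial_\alpha|$, the linearization of \eqref{dBR} at the flat sheet is
\[
\partial_ta+\Lambda b=0,\qquad \partial_tb+\Lambda a=0 .
\]
Thus $a$ is harmonic in $\R^2_+=\{(\alpha,t):t>0\}$, and prescribing the initial strength is a Dirichlet problem. The full equation is invariant under
\begin{equation}\label{scaling}
w(\alpha,t)\mapsto w(\lambda\alpha,\lambda t)+i\varphi,\qquad\lambda>0,\ \varphi\in\R .
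\end{equation}
This resembles the Dirichlet problem for harmonic maps, which Diebou Yomgne and Koch \cite{DK} solved for small $L^\infty$ or $BMO$ data by an elliptic version of the method of Koch and Tataru \cite{KT}. Their idea is to measure the gradient of the solution by a weighted supremum and a Carleson norm. Terms quadratic in the gradient are then Carleson densities, and their Dirichlet potentials are bounded. We use the following variant of their space.

\begin{definition}\label{defX}
For a locally Lipschitz $f:\R^2_+\to\mathbb C$ with $f(t):=f(\cdot,t)\in C^1(\R)$ for all $t>0$, put
\[
|f|_*=\sup_{\R^2_+}t|\nabla f|+\sup_{t>0}t^{7/4}[f_\alpha(t)]_{3/4}+\sup_I\Big(\frac1{|I|}\int_0^{|I|}\!\!\int_It|\nabla f|^2\,d\alpha\,dt\Big)^{1/2}.
\]
Here $\nabla=(\partial_\alpha,\partial_t)$, $[\,\cdot\,]_{3/4}$ is the H\"older seminorm on $\R$, and $I$ runs over all bounded intervals. Set
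\[
|f|_\X=|f|_*+\sup_{t>0}\|f(t)\|_{BMO(\R)},\qquad\|f\|_\X=\|f\|_{L^\infty(\R^2_+)}+|f|_\X,
\]
and let $\X$ be the Banach space of those $f$ for which $\|f\|_\X<\infty$.
\end{definition}

Our first result is the existence theorem. Throughout, $C$ denotes an absolute constant.

\begin{theorem}\label{theo1}
There are $\varepsilon_0,\delta_0>0$ with the following property. Let $a_0:\R\to\R$ be measurable with $\varepsilon:=\|a_0\|_{L^\infty}\le\varepsilon_0$. Then \eqref{dBR} has a solution $z(\alpha,t)=\int_0^\alpha e^{w(\beta,t)}d\beta$ on $\R^2_+$ such that
\begin{enumerate}
\item $\|\Re w\|_{L^\infty}+|w|_\X\le C\varepsilon$;
\item $w(t)$ converges in $L^1_{loc}(\R)$ as $t\to0$ to a function $w(0)$ with $\Re w(0)=a_0$;
\item for $t>0$, $w(t)$ extends holomorphically to $|\Im\alpha|<t/2$, and $|w_\alpha|\le C\varepsilon/t$ there;
\item for $t\ge0$, the curve $z(\cdot,t)$ is $(1+C\varepsilon)$-bi-Lipschitz.
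\end{enumerate}
Up to an imaginary constant, $w$ is the only solution with $\|\Re w\|_{L^\infty}+|w|_\X\le\delta_0$ and $\Re w(t)\to a_0$ in $L^1_{loc}$.
\end{theorem}

Only $a$ satisfies a Dirichlet condition. The angle $b$ receives a potential of the quadratic terms which lies in $BMO$, and our second result shows that this potential can be unbounded. Given $\alpha_0\in\R$ and a curve $z(\cdot,t)$, let $\theta(h)$ denote a branch of
\[
\arg\frac{z(\alpha_0+h,t)-z(\alpha_0,t)}h
\]
which is continuous for $h>0$ and for $h<0$. We say that $a_0$ has the \emph{jump} $2j$ at $\alpha_0$ if $a_0(\alpha_0+s\,\cdot)\to\bar a+j\sgn$ in $L^1_{loc}(\R)$ as $s\downarrow0$, for some constant $\bar a$.

\begin{theorem}\label{theo2}
In the setting of Theorem \ref{theo1}, assume that $a_0$ has the jump $2j$ at $\alpha_0$. Then the initial curve $z(\cdot,0)$ satisfies
\begin{equation}\label{rate}
\limsup_{h\to0}\Big|\frac{\theta(h)}{\log|h|}-\frac{6j^2}{\pi^2}\Big|\le C\varepsilon^3 .
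\end{equation}
If $a_0=\varepsilon\sgn$, then $z(\lambda\alpha,\lambda t)=\lambda^{1+i\mu}z(\alpha,t)$ for all $\lambda>0$, where $\mu=6\varepsilon^2/\pi^2+O(\varepsilon^3)$. In this case the initial curve consists of two exact logarithmic spirals.
\end{theorem}

Reversing time gives roll-up from analytic periodic data.

\begin{theorem}\label{theo3}
Let $T,\eta>0$ and let $S\subset\R$ be a countable $2\pi$-periodic set. There is a continuous $z:\R\times[0,T]\to\mathbb C$ with $z(\alpha+2\pi,t)=z(\alpha,t)+2\pi$ which solves \eqref{BR} for $0\le t<T$ and has the following properties.
\begin{enumerate}
\item The initial curve is holomorphic in $|\Im\alpha|<T/3$, and $|z_\alpha(\cdot,0)-1|\le\eta$ there.
\item The curve $z(\cdot,t)$ is analytic for $t<T$ and $(1+\eta)$-bi-Lipschitz for $t\le T$.
\item There is $\mu>0$ such that, at every $\alpha_0\in S$, the curve $z(\cdot,T)$ satisfies
\[
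\mu\log\frac1{|h|}\le\theta(h)\le2\mu\log\frac1{|h|}\qquad\text{for all sufficiently small }h\ne0 .
\]
\end{enumerate}
\end{theorem}

So at time $T$ both arcs issuing from $z(\alpha_0,T)$ turn around this point infinitely often, while the strength stays almost constant. If $S$ is dense, no subarc of the sheet is a graph over any line.

\begin{remark}
The solutions of Theorem \ref{theo3} are special, as are those of \cite{DR,CO}, because their reversals lie on the stable manifold of the flat sheet. We make no claim about generic analytic data, for which Moore's weaker singularity is expected to come first, or about continuation past $T$. The bound on $a_0$ enters through the factor $e^{-2a}$ in \eqref{weq} below, and we do not treat unbounded $a_0\in BMO$.
\end{remark}

\begin{remark}
Prescribing half of the data and reversing time is the strategy of \cite{DR,CO}, and the unknown $\log z_\alpha$ is that of \cite{Wu}. The pair of spaces $\X$, $\Y$ and the quadratic estimate between them are modelled on \cite{DK}. Two features of \eqref{dBR} have no counterpart there. The nonlinearity is nonlocal, and it is quasilinear, with a leading error term which is not a Carleson density. Lemma \ref{lemGamma} deals with the first point. For the second we choose unknowns in which this term becomes $\Lambda N$ with $N$ bounded. The splitting of kernels in Step 2 of Lemma \ref{lemT} follows Auscher and Axelsson \cite{AA}, and analyticity is obtained by Angenent's parameter trick \cite{An}, as in \cite{KL}.
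\end{remark}

\section{Preliminaries and auxiliary results}\label{S2}

We write $A\lesssim B$ for $A\le CB$. The mean of $f$ over an interval $J$ is $f_J$, and $\delta_hf(\alpha)=f(\alpha+h)-f(\alpha)$. On functions of at most logarithmic growth,
\begin{equation}\label{Lambda}
\Lambda f=-\frac1\pi\pv\int_\R\delta_hf\,\frac{dh}{h^2}.
\end{equation}
The letter $D$ stands for either $\partial_\alpha$ or $\Lambda$, and $D^k$ for any product of $k$ such factors. We shall use that a locally bounded map into a Banach space of functions is holomorphic as soon as all its point values are \cite[Theorem 3.1]{AN}.

\subsection{The homogeneous theory}
In order to prove analyticity we carry along a complex parameter $c$ with $|c|\le1/2$. All bounds are uniform in $c$, and the reader may take $c=0$ at first. For $\tau>0$ and $|\sigma|\le\tau$, let $P^\sigma_\tau$ be the operator with symbol $e^{-\tau|\xi|+ic\sigma\xi}$. For $c=0$ it is the Poisson semigroup $P_\tau$. Its kernel is $\pi^{-1}\tau/(\tau^2+(\alpha+c\sigma)^2)$, and therefore
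\begin{equation}\label{kernel}
|P^\sigma_\tau(\alpha)|\lesssim\frac\tau{(\tau+|\alpha|)^2},\qquad|D^kP^\sigma_\tau(\alpha)|\lesssim\frac1{(\tau+|\alpha|)^{1+k}}\quad(k=1,2,3).
\end{equation}
Put $\mathcal Hg(t)=P^t_tg$, so that $(\partial_t-c\partial_\alpha+\Lambda)\mathcal Hg=0$. Plancherel's theorem gives
\begin{equation}\label{LP}
\iint_{\R^2_+}t|D\mathcal Hg|^2\lesssim\|g\|_{L^2}^2 .
\end{equation}

\begin{lemma}\label{lemH}
If $g\in L^\infty(\R)$, then $\|\mathcal Hg\|_\X\lesssim\|g\|_{L^\infty}$ and $\mathcal Hg(t)\to g$ in $L^1_{loc}$ as $t\to0$.
\end{lemma}

\begin{proof}
The pointwise bounds and the convergence follow from \eqref{kernel}. For the Carleson bound over $I$, apply \eqref{LP} to $g1_{3I}$. By \eqref{kernel}, the rest of $g$ contributes $O(\|g\|_{L^\infty}/|I|)$ to $\nabla\mathcal Hg$ on $I\times(0,|I|)$.
\end{proof}

\subsection{The inhomogeneous problem}
Let $\Y$ be the Banach space of continuous functions on $\R^2_+$, Lipschitz in $\alpha$ for each $t$, with finite norm
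\[
\|F\|_\Y=\sup_{\R^2_+}t|F|+\sup_{\R^2_+}t^2|F_\alpha|+\sup_I\frac1{|I|}\int_0^{|I|}\!\!\int_I|F|\,d\alpha\,dt .
\]
The product rule gives $\|fg\|_\X\lesssim\|f\|_\X\|g\|_\X$ and $\|fF\|_\Y\lesssim\|f\|_\X\|F\|_\Y$. Our source terms have the form
\begin{equation}\label{G}
G=\Lambda N+F,\qquad\|N\|_\X+\|F\|_\Y\le1 .
\end{equation}
They satisfy
\begin{equation}\label{Gsup}
\|G(s)\|_{L^\infty}\lesssim s^{-1},\qquad[G(s)]_{3/4}\lesssim s^{-7/4}.
\end{equation}
For $\Lambda N$, the first bound follows by splitting \eqref{Lambda} at $|h|=s$. The second is the boundedness of the Hilbert transform in the H\"older seminorm. Define
\begin{align*}
T_1G(t)&=\int_0^tP^{t-s}_{t-s}G(s)\,ds,&T_2G(t)&=\int_t^\infty P^{t-s}_{s-t}G(s)\,ds,\\
T_3G(t)&=\int_0^\infty P^{t-s}_{t+s}G(s)\,ds,&BG&=\int_0^\infty P^{-s}_sG(s)\,ds .
\end{align*}
The last three integrals may diverge logarithmically at $s=\infty$. In each of them we integrate up to $L$, subtract the same number $\int_1^L(P_s^{-s}G(s))(0)\,ds$, and let $L\to\infty$. The limits exist by \eqref{kernel} and \eqref{Gsup}. At $s=0$, the integral $BG$ is first understood as a distribution. We have $T_3G=\mathcal HBG$ and
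\begin{equation}\label{Teq}
\begin{gathered}
(\partial_t-c\partial_\alpha+\Lambda)T_1G=G,\qquad(\partial_t-c\partial_\alpha-\Lambda)T_2G=-G,\\
(\partial_t-c\partial_\alpha+\Lambda)T_3G=0 .
\end{gathered}
\end{equation}

\begin{lemma}\label{lemT}
Let $G$ be as in \eqref{G}.
\begin{enumerate}
\item $|T_lG|_*\lesssim1$ for $l=1,2,3$, and $|T_1G|+|T_3G-T_2G|\lesssim1$.
\item $\|BG\|_{BMO}+\sup_t\|T_2G(t)\|_{BMO}\lesssim1$.
\item As $t\to0$ we have $T_1G\to0$, $T_2G\to BG$ and $T_3G\to BG$ in $L^1_{loc}(\R)$.
\item If $c=0$, $0<r\le1$, and $J=[0,r]$ or $J=[-r,0]$, then
\[
(BG)_J=\int_r^1(P_sG(s))(0)\,ds+O(1).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{Teq}, time derivatives are controlled by $DT_lG$ and $G$.

\smallskip\noindent\textbf{Step 1.} \emph{Pointwise bounds.} Fix $t$ and split the $s$-integrals at $t/2$ and $2t$.

Covering $\R$ by intervals of length $t$, we get from the Carleson condition
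\begin{equation}\label{carl}
\int_0^t\!\!\int_\R\frac t{(t+|\alpha-\beta|)^2}|F(\beta,s)|\,d\beta\,ds\lesssim1 .
\end{equation}
In the range $s<t/2$ we use \eqref{kernel} and \eqref{carl} for $F$. For $\Lambda N$ we move $\Lambda$ onto the kernel and use $|N|\le1$. This range thus contributes $O(t^{-k})$ to $D^kT_lG$ for $k=0,1,2$.

For $k=1,2$, the range $s>2t$ contributes at most $C\int_{2t}^\infty s^{-k-1}ds\lesssim t^{-k}$ to $D^kT_lG$, by \eqref{Gsup}. In this range the kernels of $T_2$ and $T_3$ differ by $O(t/s)$ in $L^1(\R)$. So it contributes $O(1)$ to $T_3G-T_2G$.

The range $t/2\le s\le2t$ contributes $O(1)$ to $T_lG$ by \eqref{Gsup}. Let $v$ be its contribution to $DT_lG$, and let $\Delta_k$ be the Littlewood--Paley projections. The operator $DP^\sigma_\tau$ has norm at most $C2^ke^{-2^k\tau/C}$ on bounded functions with frequencies of size $2^k$, and here $\tau\ge|t-s|$. Hence
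\[
\|\Delta_kv\|_{L^\infty}\lesssim\min(2^kt,1)\,\min\big(t^{-1},t^{-7/4}2^{-3k/4}\big).
\]
This gives $\|v\|_{L^\infty}\lesssim t^{-1}$ and $[v]_{3/4}\lesssim t^{-7/4}$. In the two outer ranges the H\"older bound follows by interpolating between $k=1$ and $k=2$. All assertions of (1) except the Carleson bound are now proved.

\smallskip\noindent\textbf{Step 2.} \emph{The Carleson bound.} By scaling and translation it suffices to consider $I=[-1,1]$ and $Q=I\times(0,2)$. Let $\chi$ be a smooth cut-off which equals $1$ on $[-4,4]\times[0,4]$ and vanishes outside $[-5,5]\times[0,5]$. Write $G=G'+G''$ with $G'=\Lambda(\chi N)+\chi F$.

By \eqref{kernel}, on $Q$ we have $|G''|\lesssim1$ and
\begin{equation}\label{far}
|DT_lG''|\lesssim\iint_{|\beta|+s\ge4}\Big(\frac{|N|}{(|\beta|+s)^3}+\frac{|F|}{(|\beta|+s)^2}\Big)d\beta\,ds\lesssim1 .
\end{equation}
The same bound holds for $\partial_\alpha BG''$ on $I$.

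For $G'$ we do not subtract any constant in the definitions of $T_2$, $T_3$ and $B$. Plancherel's theorem and $t|F|^2\le|F|$ give
\[
\iint t|G'|^2\lesssim\iint t|\nabla(\chi N)|^2+\iint|\chi F|\lesssim1 .
\]
Let $K(t,s,\xi)$ be the symbol of the integrand of $T_2$ or of $T_1-T_3$. Then $|K|\le e^{-|t-s||\xi|/2}$, and for $s<t$ there is an additional factor $\min(1,2s|\xi|)$. Since $(t/s)\min(1,s|\xi|)\le1+|t-s||\xi|$, we obtain
\[
\sqrt{t/s}\,|K(t,s,\xi)|\lesssim e^{-|t-s||\xi|/4}\qquad\text{for all }s,t>0 .
\]
Young's inequality in $t$, for fixed $\xi$, now yields
\[
\iint t|DT_2G'|^2+\iint t|D(T_1-T_3)G'|^2\lesssim\iint t|G'|^2\lesssim1 .
\]
In view of \eqref{LP} and $T_3=\mathcal HB$, it remains to prove that
\begin{equation}\label{BL2}
\|BG'\|_{L^2(\R)}\lesssim1 .
\end{equation}

Expand $\|B(\chi F)\|_{L^2}^2$ as a double integral over $s$ and $s'$. The kernel of $(P^{-s'}_{s'})^*P^{-s}_s$ is bounded by a multiple of the Poisson kernel at height $s+s'$. By symmetry and \eqref{carl},
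\[
\|B(\chi F)\|^2_{L^2}\lesssim\int_0^\infty\!\!\int_\R|\chi F(s)|\Big(\int_0^sP_{s+s'}|F(s')|\,ds'\Big)d\alpha\,ds\lesssim\|\chi F\|_{L^1}\lesssim1 .
\]
For the other term we use the elementary inequality
\begin{equation}\label{trace}
\sup_{t\ge0}\,|\xi|\int_0^\infty e^{-|t-s||\xi|/2}|g(s)|\,ds\lesssim\Big(\int_0^\infty s\big(|\xi|^2|g|^2+|g'|^2\big)ds\Big)^{1/2}.
\end{equation}
To see it, scale to $|\xi|=1$. For $s\le1$, $|g(s)|$ is at most $C(1+|\log s|)^{1/2}$ times the right-hand side, and for $s\ge1$ the Cauchy--Schwarz inequality applies. Take $g(s)=\widehat{\chi N}(\xi,s)$ in \eqref{trace}, square, and integrate in $\xi$. This gives $\|B\Lambda(\chi N)\|_{L^2}\lesssim1$, which completes the proof of \eqref{BL2} and of (1).

\smallskip\noindent\textbf{Step 3.} \emph{Boundary behaviour.} By \eqref{BL2} and the bound on $\partial_\alpha BG''$, the mean oscillation of $BG$ over $I$ is $O(1)$. So $\|BG\|_{BMO}\lesssim1$. Up to a constant, $T_2G(t)=B\,G(t+\cdot)$, and a forward shift in time increases the norms in \eqref{G} by at most a fixed factor. (Use the Carleson bounds on intervals longer than $t$, and the pointwise bounds on shorter ones.) This proves (2).

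We check (3) on $I$. The functions $T_lG''$ are Lipschitz on $Q$ by \eqref{far} and \eqref{Teq}, and they have the stated limits. For $\chi F\in L^1(\R^2_+)$, the convergence holds in $L^1(\R)$ by dominated convergence in $s$. For $\Lambda(\chi N)$, it holds in $L^2(\R)$ by dominated convergence in $\xi$, with the majorant given by \eqref{trace}.

Finally let $c=0$. Since $BG\in BMO$, its mean over $J$ differs by $O(1)$ from $(P_rBG)(0)=T_3G(0,r)$. In the integral defining $T_3G(0,r)$, the range $s<r$ contributes $O(1)$ by Step 1. For $s>r$, replacing $P_{r+s}$ by $P_s$ costs $O(\int_r^\infty rs^{-2}ds)=O(1)$. This proves (4).
\end{proof}

Let $\E$ be the Banach space of pairs $U=(p,b)$ of complex-valued functions with norm $\|U\|_\E=\|p\|_\X+|b|_\X$, where $b$ is taken modulo constants.

\begin{proposition}\label{propS}
For $p_0\in L^\infty(\R)$, $N\in\X$ and $F_1,F_2\in\Y$, the problem
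\begin{equation}\label{lin}
\begin{gathered}
(\partial_t-c\partial_\alpha)p+\Lambda b=F_1,\qquad(\partial_t-c\partial_\alpha)b+\Lambda p=\Lambda N+F_2,\\
p(t)\to p_0\ \text{ in }L^1_{loc}\text{ as }t\to0
\end{gathered}
\end{equation}
has a solution $U=\mathcal S_c(p_0,N,F_1,F_2)\in\E$. The operator $\mathcal S_c$ is linear, uniformly bounded, and holomorphic in $|c|<1/2$. With $G^\pm=F_1\pm(\Lambda N+F_2)$,
\begin{equation}\label{b0}
b(t)\to p_0+BG^-\quad\text{in }L^1_{loc}\text{ as }t\to0 .
\end{equation}
For $c=0$ the solution is unique in $\E$.
\end{proposition}

\begin{proof}
Put
\[
p=\mathcal Hp_0+\tfrac12\big(T_1G^++T_3G^--T_2G^-\big),\qquad b=p+T_2G^- .
\]
By \eqref{Teq}, $(\partial_t-c\partial_\alpha\pm\Lambda)(p\pm b)=G^\pm$, which is the system in \eqref{lin}. The bounds and the limits follow from Lemmas \ref{lemH} and \ref{lemT}, and the kernels are holomorphic in $c$.

If $c=0$ and the data vanish, then $p_{tt}=\Lambda^2p=-p_{\alpha\alpha}$ in the sense of distributions. So $p$ is a bounded harmonic function with zero trace, and $p=0$. Then $b_t=0$, and $|b_\alpha|\lesssim1/t$ forces $b$ to be constant.
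\end{proof}

\subsection{Reformulation of the problem}
Let $z_\alpha=e^w$. For fixed $(\alpha,t)$ and $h\neq0$, put
\[
d=\delta_hw,\qquad m=\frac{z(\alpha+h)-z(\alpha)}{h\,z_\alpha(\alpha)}=\int_0^1e^{\delta_{uh}w}\,du .
\]
The right-hand side of \eqref{dBR} equals $\frac i\pi e^{-w}\pv\int(1-e^d)m^{-2}h^{-2}dh$. By \eqref{Lambda}, equation \eqref{dBR} is therefore equivalent to
\begin{equation}\label{weq}
\partial_t\bar w=ie^{-2a}\big(\Lambda w+R(w)\big),\qquad R(w)=\frac1\pi\int_\R\Big(d+\frac{1-e^d}{m^2}\Big)\frac{dh}{h^2}.
\end{equation}
Its real and imaginary parts read
\[
e^{2a}a_t=-\Lambda b-\Im R(w),\qquad b_t=-e^{-2a}\Lambda a-e^{-2a}\Re R(w).
\]
We take $p=(e^{2a}-1)/2$ as a new unknown. By \eqref{Lambda},
\[
-e^{-2a}\Lambda a=\tfrac12\Lambda e^{-2a}+e^{-2a}R_0(a),\qquad R_0(a)=\frac1{2\pi}\int_\R\big(e^{-2\delta_ha}-1+2\delta_ha\big)\frac{dh}{h^2},
\]
and $\frac12e^{-2a}=\frac12-p+2p^2/(1+2p)$. Hence \eqref{dBR} is equivalent to the system in \eqref{lin} with $c=0$ and
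\begin{equation}\label{NF}
\begin{gathered}
N=\frac{2p^2}{1+2p},\qquad F_1=-\frac{R(w^+)-R(w^-)}{2i},\\
F_2=\frac1{1+2p}\Big(R_0(a)-\frac{R(w^+)+R(w^-)}2\Big),
\end{gathered}
\end{equation}
where $a=\frac12\log(1+2p)$ and $w^\pm=a\pm ib$. These formulas make sense for complex $U=(p,b)$, and they do not change when a constant is added to $b$. We write $\mathcal N(U)=(N,F_1,F_2)$.

The role which $|\nabla f|^2$ plays for harmonic maps is taken here by
\[
\Gamma f(\alpha,t)=\int_\R|\delta_hf(\alpha,t)|^2\,\omega^{1/2}\,\frac{dh}{h^2},\qquad\omega=1+\frac{|h|}t .
\]

\begin{lemma}\label{lemGamma}
If $|f|_*\le1$, then $|\delta_hf(\alpha,t)|\lesssim\log\omega$, and
\[
t\,\Gamma f+t^3\,\Gamma(f_\alpha)\lesssim1,\qquad\int_0^{|I|}\!\!\int_I\Gamma f\,d\alpha\,dt\lesssim|I|\quad\text{for all }I .
\]
\end{lemma}

\begin{proof}
The first bound is clear for $|h|\le t$. For $|h|>t$, integrate $\nabla f$ along the path which goes up to height $|h|$, across, and down again. Together with $|\delta_hf_\alpha|\lesssim t^{-1}\min(1,(|h|/t)^{3/4})$, this gives the two pointwise bounds on $\Gamma$.

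For the last estimate we may assume $|I|=1$. Put $e(s)=\|\nabla f(s)\|_{L^2(3I)}$, so that $\int_0^1se(s)^2ds\lesssim1$. The range $|h|>1$ contributes at most
\[
C\int_0^1\!\!\int_1^\infty\log^2(1+h/t)\,(h/t)^{1/2}\,\frac{dh}{h^2}\,dt\lesssim1 .
\]
For $|h|\le t$ we have $\|\delta_hf(t)\|_{L^2(I)}\le|h|e(t)$, so this range contributes at most $C\int_0^1te(t)^2dt$. For $t<|h|\le1$, the same path and the Cauchy--Schwarz inequality give
\[
\|\delta_hf(t)\|^2_{L^2(I)}\le\Big(|h|e(|h|)+2\int_t^{|h|}e\,ds\Big)^2\lesssim h^2e(|h|)^2+t^{-1/4}\int_t^{|h|}s^{5/4}e(s)^2ds .
\]
Multiply by $t^{-1/2}|h|^{-3/2}$ and integrate in $t$ and $h$. Both terms give at most $C\int_0^1se(s)^2ds$. For the second one we use $\int_0^st^{-3/4}dt\int_s^\infty h^{-3/2}dh=8s^{-1/4}$.
\end{proof}

We also need a consequence of the John--Nirenberg inequality. If $\|g\|_{BMO}$ is small, then for every interval $J$
\begin{equation}\label{JN}
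(e^g)_J=e^{g_J}\big(1+O(\|g\|_{BMO})\big).
\end{equation}

\begin{lemma}\label{lemN}
The map $\mathcal N$ is holomorphic from a ball around $0$ in $\E$ to $\X\times\Y\times\Y$, and $\|\mathcal N(U)\|\lesssim\|U\|_\E^2$ on this ball.
\end{lemma}

\begin{proof}
Since $\X$ is an algebra, $N$, $a$ and $(1+2p)^{-1}$ are holomorphic functions of $p$ with values in $\X$, and $\|N\|_\X\lesssim\|p\|_\X^2$. Let $w=w^\pm$, so that $|w|_\X\lesssim\|U\|_\E$. If the ball is small, Lemma \ref{lemGamma} gives $e^{|\delta_{uh}w|}\le\omega^{1/20}$ for $0\le u\le1$. Applying \eqref{JN} to $w(t)-w(\alpha,t)$ on the interval between $\alpha$ and $\alpha+h$, we obtain $|m|+|m|^{-1}\lesssim\omega^{1/20}$. Put
\[
\rho(f)^2=|\delta_hf|^2+\int_0^1|\delta_{uh}f|^2du .
\]
Then $|1-e^d|+|1-m|\lesssim\omega^{1/20}\rho(w)$ and $|\partial_\alpha m|\lesssim\omega^{1/20}\rho(w_\alpha)$. The integrand $\Psi=d+(1-e^d)m^{-2}$ of $R$ satisfies
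\begin{align*}
\Psi&=(d+1-e^d)+(1-e^d)\frac{1-m^2}{m^2},\\
\partial_\alpha\Psi&=\frac{m^2-e^d}{m^2}\,\delta_hw_\alpha-\frac{2(1-e^d)}{m^3}\,\partial_\alpha m .
\end{align*}
Consequently $|\Psi|\lesssim\omega^{1/2}\rho(w)^2$ and $|\partial_\alpha\Psi|\lesssim\omega^{1/2}\rho(w)\rho(w_\alpha)$. The substitution $h\mapsto h/u$ shows that $\int\omega^{1/2}\rho(f)^2h^{-2}dh\le2\Gamma f$. Hence
\[
|R(w)|\lesssim\Gamma w,\qquad|\partial_\alpha R(w)|\lesssim\big(\Gamma w\cdot\Gamma(w_\alpha)\big)^{1/2}.
\]
The same bounds hold for $R_0(a)$, with $a$ in place of $w$. Lemma \ref{lemGamma} now gives $\|R(w)\|_\Y+\|R_0(a)\|_\Y\lesssim\|U\|_\E^2$. The point values of these functions are holomorphic in $U$, and the lemma follows.
\end{proof}

\section{Proofs of the main results}\label{S3}

\subsection{Proof of Theorem \ref{theo1}}
Put $p_0=(e^{2a_0}-1)/2$ and consider the equation
\begin{equation}\label{fixed}
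U=\mathcal S_c\big(p_0,\mathcal N(U)\big).
\end{equation}
By Lemma \ref{lemN} and Cauchy's estimate, $\mathcal N$ has Lipschitz constant $O(\delta)$ on the closed ball of radius $\delta$ in $\E$. Fix a small $\delta$, and then take $\varepsilon_0$ small. By Proposition \ref{propS}, the right-hand side of \eqref{fixed} is a $\frac12$-contraction of this ball. So \eqref{fixed} has a unique solution $U_c$ in the ball, and $\|U_c\|_\E\lesssim\varepsilon$. As a uniform limit of the Picard iterates, $U_c$ is holomorphic in $c$.

The solution $U_0=(p,b)$ is real, because all iterates are. Put $w=\frac12\log(1+2p)+ib$. Then $z=\int_0^\alpha e^w$ solves \eqref{dBR}, and (1) holds. Property (2) follows from \eqref{lin} and \eqref{b0}. Since $\Re w$ is bounded, it also shows that $z$ is continuous up to $t=0$. Applying \eqref{JN} to $w(t)$, we find
\[
|z(\alpha,t)-z(\beta,t)|=(1+O(\varepsilon))|\alpha-\beta|,
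\]
first for $t>0$ and then for $t=0$. This is (4).

For real $c$, the substitution $f\mapsto f(\alpha+ct,t)$ is bounded on $\E$. It commutes with $\mathcal N$, and it transforms $\mathcal S_0$ into $\mathcal S_c$. After decreasing $\varepsilon_0$, uniqueness in the ball gives $U_c(\alpha,t)=U_0(\alpha+ct,t)$. Therefore $c\mapsto w_\alpha(\alpha+ct,t)$ extends holomorphically to $|c|<1/2$, with the bound $C\varepsilon/t$. This proves (3).

Finally, consider any solution in the uniqueness class of the theorem. If $\delta_0$ is small, its pair $(p,b)$ lies in the ball of radius $\delta$. It solves \eqref{lin} with $c=0$ and the source \eqref{NF}. By the uniqueness part of Proposition \ref{propS} it satisfies \eqref{fixed}, so it equals $U_0$. \qed

\subsection{Proof of Theorem \ref{theo2}}
We may assume $\alpha_0=0$. In this proof the terms $O(1)$ are bounded as $h\to0$.

\smallskip\noindent\textbf{Step 1.} \emph{Reduction to the source term.} Let $J$ be the interval between $0$ and $h$. By \eqref{JN} applied to $w(0)$, we have $\theta(h)=b(0)_J+O(1)$. Then \eqref{b0} and Lemma \ref{lemT}(4) give
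\begin{equation}\label{theta}
\theta(h)=\int_{|h|}^1(P_sG^-(s))(0)\,ds+O(1),\qquad G^-=F_1-\Lambda N-F_2 .
\end{equation}

\smallskip\noindent\textbf{Step 2.} \emph{The quadratic part.} Put $f(t)=P_ta_0$. Since $p_0=a_0+O(\varepsilon^2)$, equation \eqref{fixed} gives $\|U_0-(f,f)\|_\E\lesssim\varepsilon^2$. By Lemma \ref{lemN}, $\mathcal N(U_0)$ differs by $O(\varepsilon^3)$ from the quadratic Taylor term of $\mathcal N$ evaluated at $(f,f)$.

The quadratic Taylor term of $R$ is
\[
R_2(g)=\frac1\pi\int_\R\Big(2\,\delta_hg\int_0^1\delta_{uh}g\,du-\frac12(\delta_hg)^2\Big)\frac{dh}{h^2}.
\]
That of $R_0$ is $\frac1\pi\int(\delta_hg)^2h^{-2}dh=2g\Lambda g-\Lambda(g^2)$. To first order $w^\pm=(1\pm i)f$, and $R_2((1\pm i)f)=\pm2iR_2(f)$. So the quadratic parts of $N$, $F_1$ and $F_2$ are $2f^2$, $-2R_2(f)$ and $2f\Lambda f-\Lambda(f^2)$. With \eqref{Gsup} we conclude that
\[
G^-(s)=-2R_2(f)-\Lambda(f^2)-2f\Lambda f+O(\varepsilon^3/s).
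\]
Because $f_s=-\Lambda f$, we have $-P_s(\Lambda(f^2)+2f\Lambda f)=\partial_s\big(P_s(f(s)^2)\big)$. The integral of this term over $(|h|,1)$ is bounded. Hence \eqref{theta} becomes
\begin{equation}\label{theta2}
\theta(h)=-2\int_{|h|}^1q(s)\frac{ds}s+O\Big(\varepsilon^3\log\frac1{|h|}\Big)+O(1),
\end{equation}
where $q(s)=s\,\big(P_sR_2(f(s))\big)(0)$. By scaling, $q(s)=(P_1R_2(g_s))(0)$ with $g_s=P_1[a_0(s\,\cdot)]$. The functions $g_s$ are uniformly bounded and uniformly Lipschitz. As $s\to0$ they converge locally uniformly to $\bar a+jg$, where $g=P_1\sgn$. By dominated convergence,
\begin{equation}\label{qlim}
\lim_{s\to0}q(s)=j^2\,(P_1R_2(g))(0).
\end{equation}

\smallskip\noindent\textbf{Step 3.} \emph{The constant.} The Fourier transform of $g'$ is $2e^{-|\xi|}$, so
\[
\delta_hg(\alpha)=\frac1\pi\int_\R e^{-|\xi|+i\xi\alpha}\,\frac{e^{i\xi h}-1}{i\xi}\,d\xi .
\]
Moreover, by \eqref{Lambda},
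\[
k(\xi,\zeta):=\frac1\pi\int_\R(e^{i\xi h}-1)(e^{i\zeta h}-1)\frac{dh}{h^2}=|\xi|+|\zeta|-|\xi+\zeta| .
\]
The integral of the modulus of this integrand is $O(|\xi\zeta|^{1/2})$, which justifies the use of Fubini's theorem below. Let $x=\min(|\xi|,|\zeta|)$ and $y=\max(|\xi|,|\zeta|)$. Then $k=2x$ if $\xi\zeta<0$, and $k=0$ otherwise. The symmetrized symbol of $R_2$ is
\[
r(\xi,\zeta)=\int_0^1\big(k(\xi,u\zeta)+k(u\xi,\zeta)\big)du-\frac12k(\xi,\zeta).
\]
It vanishes for $\xi\zeta>0$. For $\xi\zeta<0$ it equals
\[
x+\Big(2x-\frac{x^2}y\Big)-x=2x-\frac{x^2}y,
\]
and in this case $|\xi|+|\zeta|+|\xi+\zeta|=2y$. Therefore
\begin{align*}
(P_1R_2(g))(0)&=\frac1{\pi^2}\iint_{\xi\zeta<0}\frac{r(\xi,\zeta)}{|\xi\zeta|}\,e^{-2y}\,d\xi\,d\zeta\\
&=\frac4{\pi^2}\int_0^\infty\!\!\int_0^y\Big(2-\frac xy\Big)\frac{e^{-2y}}y\,dx\,dy=\frac3{\pi^2}.
\end{align*}
Together with \eqref{theta2} and \eqref{qlim}, this proves \eqref{rate}.

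\smallskip\noindent\textbf{Step 4.} \emph{Self-similar data.} Let $a_0=\varepsilon\sgn$. The datum, the equation and the norms are invariant under \eqref{scaling}. By uniqueness, $w(\lambda\alpha,\lambda t)=w(\alpha,t)+i\varphi(\lambda)$ for a real function $\varphi$. It is continuous and satisfies $\varphi(\lambda\lambda')=\varphi(\lambda)+\varphi(\lambda')$, so $\varphi(\lambda)=\mu\log\lambda$. Integrating in $\alpha$ gives $z(\lambda\alpha,\lambda t)=\lambda^{1+i\mu}z(\alpha,t)$. Then $\theta(h)=\mu\log|h|+O(1)$, and \eqref{rate} gives the value of $\mu$. \qed

\section{Periodic sheets and roll-up in finite time}\label{S4}

We first pass from \eqref{dBR} to the Birkhoff--Rott equation itself.

\begin{lemma}\label{lemP}
Let $a_0$ in Theorem \ref{theo1} be $2\pi$-periodic. Then $w$ is $2\pi$-periodic in $\alpha$, and $z(\alpha+2\pi,t)-z(\alpha,t)=2\pi\ell$ for a constant $\ell$ with $|\ell|=1+O(\varepsilon)$. After adding to $z$ a function of $t$ which is continuous on $[0,\infty)$, equation \eqref{BR} holds for $t>0$.
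\end{lemma}

\begin{proof}
By uniqueness, $w(\alpha+2\pi,t)-w(\alpha,t)$ is a constant. It vanishes because $|w_\alpha|\lesssim1/t$. Hence $z(\alpha+2\pi,t)-z(\alpha,t)=2\pi\ell(t)$, and $|\ell(t)|=1+O(\varepsilon)$ by Theorem \ref{theo1}(4). The right-hand side of \eqref{BR} is
\[
V(\alpha,t)=\frac1{\pi i}\int_0^\infty\frac{2z(\alpha)-z(\alpha+h)-z(\alpha-h)}{(z(\alpha)-z(\alpha+h))(z(\alpha)-z(\alpha-h))}\,dh .
\]
The numerator is $O(\min(h^2/t,h,1))$, and the denominator has size $h^2$. So $V$ is well defined and periodic in $\alpha$, and $|V|\lesssim1+|\log t|$. Differentiation under the integral sign shows that $\partial_\alpha V$ is the right-hand side of \eqref{dBR}. Thus $\partial_t\bar z-V$ does not depend on $\alpha$. Comparing its values at $\alpha$ and $\alpha+2\pi$, we see that $\ell$ is constant. Since $z(0,t)=0$, it remains to add $\int_0^t\overline{V(0,s)}\,ds$ to $z$.
\end{proof}

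\begin{proof}[Proof of Theorem \ref{theo3}]
We begin by constructing a periodic function $\sigma$ with $|\sigma|\le1$ which has the jump $2$ at every point of $S$. Enumerate the image of $S$ in $\R/2\pi\mathbb Z$ as $\alpha_1,\alpha_2,\dots$, without repetitions, and put
\[
r_k=2^{-k}\min\Big(1,\ \min_{l<k}\operatorname{dist}(\alpha_k,\alpha_l)^2\Big).
\]
Let $\sigma_0=0$. Let $\sigma_k=\sgn(\alpha-\alpha_k)$ on the arc $|\alpha-\alpha_k|<r_k$, and $\sigma_k=\sigma_{k-1}$ elsewhere. Since $\sum r_k<\infty$, the $\sigma_k$ converge almost everywhere to a function $\sigma$. Suppose that an arc with index $k>l$ meets the $s$-neighbourhood of $\alpha_l$. Then $\operatorname{dist}(\alpha_k,\alpha_l)\le2s$, because $r_k\le\frac12\operatorname{dist}(\alpha_k,\alpha_l)$. All such arcs together have length at most $8s^2$. So $\sigma$ has the jump $2$ at $\alpha_l$.

Let $\tilde z$ be the solution of \eqref{BR} given by Theorem \ref{theo1} and Lemma \ref{lemP} for $a_0=\varepsilon\sigma$. Equation \eqref{BR} is invariant under $z\mapsto\ell^{-1}z(\alpha,|\ell|^2t)$ and under $z\mapsto\bar z(\alpha,T-t)$. Hence
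\[
z(\alpha,t)=\overline{\ell^{-1}\,\tilde z\big(\alpha,|\ell|^2(T-t)\big)}
\]
solves \eqref{BR} for $t<T$, is continuous for $t\le T$, and satisfies $z(\alpha+2\pi,t)=z(\alpha,t)+2\pi$.

For small $\varepsilon$, property (2) follows from parts (3) and (4) of Theorem \ref{theo1}. Part (3) also shows that $\log z_\alpha(\cdot,0)$ is periodic and holomorphic in $|\Im\alpha|<T/3$, with oscillation $O(\varepsilon(1+1/T))$ there. The mean of $z_\alpha$ over a period is $1$, so (1) holds once $\varepsilon$ is small in terms of $T$ and $\eta$.

Finally, complex conjugation changes the sign of $\theta$. Theorem \ref{theo2} with $j=\varepsilon$ therefore gives, at every $\alpha_0\in S$,
\[
\limsup_{h\to0}\Big|\frac{\theta(h)}{\log(1/|h|)}-\frac{6\varepsilon^2}{\pi^2}\Big|\le C\varepsilon^3
\]
for the curve $z(\cdot,T)$. For small $\varepsilon$ this yields (3) with $\mu=4\varepsilon^2/\pi^2$.
\end{proof}

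\end{document}
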